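\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\R}{{\mathbf R}}
\newcommand{\ld}{{\lambda}}
\newcommand{\J}{{\mathcal J}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\diver}{div}

\begin{document}

\begin{abstract}
We consider the heat equation with Dirichlet conditions in a bounded domain that is either of class $\mathcal C^1$ or convex. We show that a solution at time $T$ is controlled by the $L^1$ norm of its normal derivative on an arbitrary subset of positive measure of the lateral boundary. Such an estimate was known on real-analytic parts of the boundary. We also treat Neumann and Robin conditions in $\mathcal C^{1,1}$ domains. Null controllability from measurable boundary sets and the bang-bang property of time optimal boundary controls follow.
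\end{abstract}

\title[Boundary observability from measurable sets]{Boundary observability of the heat equation from measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^d$, $d\geq2$, be a bounded Lipschitz domain, with surface measure $\sigma$ and outward normal $\nu$. We consider real solutions of
\begin{align}
\label{heat}
\begin{cases}
\partial_tu=\Delta u & \text{in }\Omega\times(0,\infty),\\
u=0 & \text{on }\partial\Omega\times(0,\infty),
\end{cases}
\end{align}
with $u(0)\in L^2(\Omega)$. For a measurable set $\J\subset\partial\Omega\times(0,T)$ we write $|\J|$ for its measure with respect to $d\sigma\,dt$. The question studied in this paper is the following:\\
If $|\J|>0$, is there a constant $C$ such that
\begin{align}
\label{obs}
\|u(T)\|_{L^2(\Omega)}\leq C\int_{\J}|\partial_\nu u|\,d\sigma\,dt
\end{align}
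for all solutions of \eqref{heat}?

By duality, \eqref{obs} says that every initial temperature can be brought to zero by a bounded boundary control acting on $\J$ only. Measurable sets arise naturally here: to prove that a time optimal control saturates its constraint, one has to control the equation from the set where it does not, and nothing is known in advance about that set.

For open sets and smooth domains, null controllability goes back to \cite{LR} and \cite{FI}. For measurable subsets of the \emph{interior}, observability was proved in \cite{AEWZ}, and in \cite{BM} for Lipschitz coefficients. For measurable subsets of the boundary, the best result we know of is the one below; see \cite{EMZ} for other equations in the analytic category. Following \cite{AEWZ}, we call $\Omega$ locally star-shaped if every boundary point lies in some ball $B(x,r)$, $x\in\Omega$, such that $\Omega\cap B(x,r)$ is star-shaped with respect to $x$.

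\begin{thmx}[\cite{AEWZ}, Theorems 2 and 3]
\label{analytic}
Let $\Omega$ be a bounded, locally star-shaped Lipschitz domain, and let $\Sigma$ be an open part of $\partial\Omega$ that is real-analytic. Then \eqref{obs} holds for every $\J\subset\Sigma\times(0,T)$ with $|\J|>0$.
\end{thmx}

The proof relies on the analyticity of $\partial_\nu u$ along $\Sigma$. As far as we know, the question has remained open without it, even for $\mathcal C^\infty$ boundaries. Our first result gives a positive answer under assumptions that allow $\partial_\nu u$ to be discontinuous.

\begin{definition}
Let $B$ be a ball centered on $\partial\Omega$. We say that $\partial\Omega$ is $\tau$-Lipschitz in $B$ if, after a rigid motion, $\Omega\cap B=\{x_d>\varphi(x')\}\cap B$ for a function $\varphi$ with Lipschitz constant at most $\tau$.
\end{definition}

\begin{theorem}
\label{dirichlet}
There is $\tau=\tau(d)>0$ with the following property. Let $\Omega$ be a bounded, locally star-shaped Lipschitz domain, and suppose that $\sigma$-almost every boundary point is the center of a ball in which $\partial\Omega$ is $\tau$-Lipschitz. Then \eqref{obs} holds for every $T>0$ and every $\J\subset\partial\Omega\times(0,T)$ with $|\J|>0$.

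If $\J=\Gamma\times(0,T)$ and $T\leq1$, the constant can be taken to be $e^{C/T}$, where $C$ depends only on $\Omega$ and $\sigma(\Gamma)$.
\end{theorem}

\begin{remark}
The theorem applies to all bounded $\mathcal C^1$ domains, and more generally to domains whose boundary is $\tau$-Lipschitz near every point; these are locally star-shaped by Lemma 1 of \cite{LMNN}. It also applies to all bounded convex domains. Indeed, almost every boundary point of a convex domain has a unique supporting hyperplane, and the normals at nearby points are close to its normal. The proof uses the $\tau$-Lipschitz condition only near $\J$, so it recovers Theorem \ref{analytic} as well.
\end{remark}

Our second result concerns the boundary condition
\begin{align}
\label{robinbc}
\partial_\nu u+\beta u=0\quad\text{on }\partial\Omega\times(0,\infty),
\end{align}
for which the observed quantity is the temperature itself.

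\begin{theorem}
\label{robin}
Let $\Omega$ be a bounded $\mathcal C^{1,1}$ domain and $\beta$ a real Lipschitz function on $\partial\Omega$. For every $T>0$ and every $\J\subset\partial\Omega\times(0,T)$ with $|\J|>0$ there is $C$ such that
\begin{align*}
\|u(T)\|_{L^2(\Omega)}\leq C\int_\J|u|\,d\sigma\,dt
\end{align*}
for all solutions of the heat equation that satisfy \eqref{robinbc} and have $u(0)\in L^2(\Omega)$.
\end{theorem}

To state the consequences for control, let $y$ solve the heat equation with $y(0)=y_0\in L^2(\Omega)$ and with boundary data $y=f$ in the setting of Theorem \ref{dirichlet}, or $\partial_\nu y+\beta y=f$ in that of Theorem \ref{robin}.

\begin{corollary}
\label{control}
In both settings the following holds.
\begin{enumerate}[(i)]
\item If $\J\subset\partial\Omega\times(0,T)$ and $|\J|>0$, there is a control $f$ vanishing outside $\J$ such that $y(T)=0$ and $\|f\|_{L^\infty}\leq C\|y_0\|_{L^2(\Omega)}$, with $C$ independent of $y_0$.
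\item Let $\sigma(\Gamma)>0$ and $y_0\neq0$. Suppose that, among the controls with $|f|\leq1$ that vanish outside $\Gamma\times(0,\infty)$, the control $f$ brings $y_0$ to zero in the least possible time $T$. Then $|f|=1$ almost everywhere on $\Gamma\times(0,T)$, and $f$ is unique there.
\end{enumerate}
\end{corollary}

The method comes from nodal geometry. To bound the zero set of a Steklov eigenfunction near the boundary, Decio \cite{De} subdivides boundary cubes and uses a hyperplane lemma to halve the doubling index in one of the pieces; the resulting recursion has a solution that is linear in the index. This iteration originates in the work of Logunov, Malinnikova, Nadirashvili and Nazarov \cite{LMNN}. We apply it to the logarithmic integral of the boundary data in place of the nodal measure. The outcome is Theorem \ref{jensen} below, which takes the role that analyticity has in \cite{AEWZ}. For Theorem \ref{robin} we also use the other device of \cite{De}, introduced in \cite{BL}: a Robin condition is turned into a Neumann condition by a positive factor, and the solution is then reflected.

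\begin{remark}
Theorem \ref{jensen} is a quantitative form of Tolsa's theorem \cite{T}, according to which a non-zero harmonic function that vanishes on an open part of a $\mathcal C^1$ boundary has non-zero normal derivative almost everywhere there. For earlier results see \cite{AEK}, \cite{AE}. The decay of the doubling index along typical chains of cubes is also the mechanism of \cite{T} and \cite{Ga}, and it was used for interior sublevel sets in \cite{LM}. In $\mathcal C^{1,1}$ domains, quantitative uniqueness from boundary sets for elliptic equations was studied in \cite{BZ} and \cite{LW}, and we claim little novelty for the elliptic part of Section \ref{sec:robin}. The passage to the heat equation uses known tools: an additional variable as in \cite{Li}, \cite{LR}, and the telescoping series of \cite{Mi}, \cite{PW}, \cite{AEWZ}.
\end{remark}

\subsection*{Plan of the paper}
In Section \ref{sec:obs} we state Theorem \ref{jensen} and derive Theorem \ref{dirichlet} from it. Section \ref{sec:jensen} contains the iteration at the boundary and the proof of Theorem \ref{jensen}. Theorem \ref{robin} is proved in Section \ref{sec:robin}, and Corollary \ref{control} in Section \ref{sec:control}.

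\section{Observability with Dirichlet conditions}
\label{sec:obs}
We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $\phi_j$, $\ld_j$ for orthonormal Dirichlet eigenfunctions and their eigenvalues. Normal derivatives are understood in the sense of Green's formula. In a Lipschitz domain the Rellich inequality
\begin{align}
\label{rellich}
\|\partial_\nu v\|_{L^2(\partial\Omega)}^2\leq C\|\nabla v\|\,(\|\nabla v\|+\|\Delta v\|)
\end{align}
holds for $v\in H^1_0(\Omega)$ with $\Delta v\in L^2(\Omega)$; see \cite{Ne}, Chapter 5. After a cut-off, it shows that a harmonic function vanishing on an open part of a Lipschitz boundary has a normal derivative in $L^2_{loc}$ there. Together with the Weyl bound $\ld_j\geq cj^{2/d}-C$, it also gives
\begin{align}
\label{traces}
\sum_je^{-\ld_js/4}\|\partial_\nu\phi_j\|^2_{L^2(\partial\Omega)}\leq e^{C/s},\qquad 0<s\leq1.
\end{align}
Local star-shapedness enters only through the spectral inequality.

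\begin{thmx}[\cite{AEWZ}, Theorem 3]
\label{spectral}
Let $\Omega$ be a bounded, locally star-shaped Lipschitz domain and let $\omega\subset\Omega$ be a ball. There is $C$ such that
\begin{align}
\label{spec}
\|F\|\leq Ce^{C\sqrt\ld}\|F\|_{L^2(\omega)}
\end{align}
for all $\ld\geq0$ and all $F$ in the span of $\{\phi_j:\ld_j\leq\ld\}$.
\end{thmx}

The new ingredient is the following estimate for harmonic functions, whose proof is postponed to the next section. We will use it with $n=d+1$.

\begin{theorem}
\label{jensen}
There are positive constants $\tau,\rho,C$, depending only on $n$, with $\rho<1$, for which the following holds. Let $B\subset\R^n$ be the unit ball and $D=\{x_n>\varphi(x')\}$, where $\varphi(0)=0$ and $\varphi$ has Lipschitz constant at most $\tau$. Let $h\not\equiv0$ be harmonic in $D\cap B$, continuous in its closure and equal to zero on $\partial D\cap B$. Then
\begin{align}
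\label{logint}
\int_{\partial D\cap\rho B}\log^+\frac{\|h\|_{L^2(D\cap B)}}{|\partial_\nu h|}\,d\sigma\leq C\left(1+\log\frac{\|h\|_{L^2(D\cap B)}}{\|h\|_{L^2(D\cap\rho B)}}\right).
\end{align}
\end{theorem}

The functions $\operatorname{Im}(x_1+ix_n)^N$ in a half-space show that the right-hand side has the correct order. Now let $E\subset\partial D\cap\rho B$ have measure $a>0$, and normalize $\|h\|_{L^2(D\cap B)}=1$. By Jensen's inequality and \eqref{logint},
\begin{align*}
-\log\left(\frac1a\int_E|\partial_\nu h|\right)\leq\frac1a\int_E\log\frac1{|\partial_\nu h|}\leq\frac Ca\left(1-\log\|h\|_{L^2(D\cap\rho B)}\right).
\end{align*}
We may increase $C$ so that $\theta=a/C<1$. Undoing the normalization, we get
\begin{align}
\label{twoconst}
\|h\|_{L^2(D\cap\rho B)}\leq e\left(\frac1a\int_E|\partial_\nu h|\,d\sigma\right)^{\theta}\|h\|_{L^2(D\cap B)}^{1-\theta}.
\end{align}
The same inequality then holds for every $E$ of measure at least $a$.

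In the time variable we use the classical counterpart of \eqref{twoconst}.

\begin{lemma}
\label{onevar}
Let $g$ be holomorphic in $\{\operatorname{Re}z>s/8\}$ with $|g|\leq G$, and let $S\subset(s/2,s)$ have measure at least $bs$, $b>0$. There are $C$ and $\theta\in(0,1)$, depending only on $b$, such that
\begin{align*}
\sup_{|z-s|\leq s/2}|g(z)|\leq C\left(\frac1s\int_S|g|\,dt\right)^\theta G^{1-\theta}.
\end{align*}
\begin{proof}
Scale to $s=G=1$ and put $\eta=2|S|^{-1}\int_S|g|$. We may assume $0<\eta<1$. The compact set $K=\{t\in[1/2,1]:|g(t)|\leq\eta\}$ has measure at least $b/2$. Let $U$ be the Green potential, in the half-plane, of Lebesgue measure on $K$. Then $U\leq C_1$ everywhere and $U\geq c_1b$ in the disc $|z-1|\leq1/2$, with absolute constants. The maximum principle in the complement of $K$ gives $\log|g|\leq C_1^{-1}U\log\eta$, and the lemma follows.
\end{proof}
\end{lemma}

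Let $\tau,\rho$ be the constants of Theorem \ref{jensen} for $n=d+1$. By a \emph{patch} we mean a set $\Sigma=\partial\Omega\cap B(x_0,\rho R/2)$, where $x_0\in\partial\Omega$ and $\partial\Omega$ is $\tau$-Lipschitz in $B(x_0,R)$.

\begin{proposition}
\label{interp}
Let $\Sigma$ be a patch and $a>0$. There are $C$ and $\theta\in(0,1)$, depending on $\Omega$, $\Sigma$ and $a$, such that
\begin{align}
\label{interpolation}
\|u(s)\|\leq e^{C/s}\left(\int_\J|\partial_\nu u|\right)^\theta\|u(0)\|^{1-\theta}
\end{align}
whenever $u$ solves \eqref{heat}, $0<s\leq1$, $\J\subset\Sigma\times(s/2,s)$ and $|\J|\geq as$.
\begin{proof}
Write $u(0)=\sum c_j\phi_j$, assume $\|u(0)\|=1$, and let $\varepsilon=\int_\J|\partial_\nu u|$. For $x\in\partial\Omega$ set
\begin{align*}
g(x,z)=\sum_jc_je^{-\ld_jz}\partial_\nu\phi_j(x),\qquad G(x)=\sum_j|c_j|e^{-\ld_js/8}|\partial_\nu\phi_j(x)|.
\end{align*}
By \eqref{traces} and the Cauchy--Schwarz inequality, $\|G\|_{L^2(\partial\Omega)}\leq e^{C/s}$. For almost every $x$ the function $g(x,\cdot)$ is therefore holomorphic in $\{\operatorname{Re}z>s/8\}$ and bounded there by $G(x)$. For real times it equals $\partial_\nu u(x,\cdot)$.

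Let $\J_x=\{t:(x,t)\in\J\}$, and let $\Gamma$ be the set of $x\in\Sigma$ with $|\J_x|\geq as/(2\sigma(\Sigma))$. Since $as\leq|\J|\leq\sigma(\Gamma)s/2+as/2$, we have $\sigma(\Gamma)\geq a$. Put $g^*(x)=\sup_{|z-s|\leq s/2}|g(x,z)|$. Applying Lemma \ref{onevar} at the points of $\Gamma$ and then H\"older's inequality, we obtain
\begin{align}
\label{gstar}
\int_\Gamma g^*\,d\sigma\leq C(\varepsilon/s)^{\theta_1}\|G\|_{L^1(\partial\Omega)}^{1-\theta_1}\leq e^{C/s}\varepsilon^{\theta_1}.
\end{align}

We now add a variable $\xi\in\R$ and define
\begin{align*}
h(x,\xi)=\sum_jc_je^{-\ld_js}\cosh(\xi\sqrt{\ld_j})\,\phi_j(x).
\end{align*}
This function is harmonic in $D=\Omega\times\R$ and vanishes on $\partial D$, so it is continuous in $\overline D$. Moreover $h(\cdot,0)=u(s)$, and $\|h(\cdot,\xi)\|\leq e^{\xi^2/(4s)}$ because $|\xi|\sqrt\ld\leq\ld s+\xi^2/(4s)$. Expanding the hyperbolic cosine gives
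\begin{align*}
\partial_\nu h(x,\xi)=\sum_{i\geq0}\frac{(-1)^i\xi^{2i}}{(2i)!}\,\partial_z^ig(x,s);
\end{align*}
the double series converges absolutely when $G(x)<\infty$. Cauchy's estimates give $|\partial_z^ig(x,s)|\leq i!\,(2/s)^ig^*(x)$. Since $i!/(2i)!\leq1/i!$, it follows that
\begin{align}
\label{lift}
|\partial_\nu h(x,\xi)|\leq e^{2\xi^2/s}g^*(x).
\end{align}

Let $B\subset\R^{d+1}$ be the ball of radius $R$ centered at $(x_0,0)$. The boundary of $D$ is $\tau$-Lipschitz in $B$, and $E=\Gamma\times(-\rho R/2,\rho R/2)$ is a subset of $\partial D\cap\rho B$ of measure at least $a\rho R$. We apply \eqref{twoconst}, rescaled to $B$, and use \eqref{gstar} and \eqref{lift}. The result is
\begin{align*}
\|h\|_{L^2(D\cap\rho B)}\leq e^{C/s}\varepsilon^{\theta_2}
\end{align*}
for some $\theta_2\in(0,1)$. Fix a ball $\omega\subset\Omega$ with $\overline\omega\times\{0\}\subset D\cap\rho B$. By the interior estimate for harmonic functions,
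\begin{align}
\label{local}
\delta:=\|u(s)\|_{L^2(\omega)}\leq e^{C/s}\varepsilon^{\theta_2}.
\end{align}

It remains to pass from $\omega$ to $\Omega$. The part of $u(s)$ with eigenvalues greater than $\ld$ has norm at most $e^{-\ld s}$. Hence \eqref{spec} gives, for every $\ld\geq0$,
\begin{align*}
\|u(s)\|\leq Ce^{C\sqrt\ld}(\delta+e^{-\ld s})\leq e^{C/s}\left(e^{\ld s/2}\delta+e^{-\ld s/2}\right).
\end{align*}
As $\delta\leq1$, we can choose $e^{-\ld s}=\delta$, or let $\ld\to\infty$ if $\delta=0$. Thus $\|u(s)\|\leq2e^{C/s}\delta^{1/2}$, and \eqref{local} completes the proof.
\end{proof}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Countably many patches cover almost all of $\partial\Omega$, so we can assume that $\J\subset\Sigma\times(0,T)$ for one patch $\Sigma$. Let $t_*\in(0,T)$ be a Lebesgue point of the function $j(t)=\sigma(\{x:(x,t)\in\J\})$ at which $j(t_*)>0$, and put $a=j(t_*)/4$. Take $C,\theta$ from Proposition \ref{interp}, and set $b=(C+1)/\theta$ and $q=b/(b+1)$. For a small $L>0$ define
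\begin{align*}
t_i=t_*+q^iL,\qquad s_i=t_i-t_{i+1},\qquad \J_i=\J\cap\big(\Sigma\times(t_i-s_i/2,t_i)\big),
\end{align*}
for $i\geq0$. The ratio $s_i/(t_i-t_*)=1-q$ is fixed. By the Lebesgue point property we can therefore choose $L\leq\min(1,T-t_*)$ so that $|\J_i|\geq as_i$ for all $i$.

Apply \eqref{interpolation} on $(t_{i+1},t_i)$. The inequality $X^\theta Y^{1-\theta}\leq X+Y$, with $Y=e^{-1/s_i}\|u(t_{i+1})\|$, gives
\begin{align*}
\|u(t_i)\|\leq e^{b/s_i}\int_{\J_i}|\partial_\nu u|+e^{-1/s_i}\|u(t_{i+1})\|.
\end{align*}
Since $(b+1)/s_i=b/s_{i+1}$, this can be written as
\begin{align*}
e^{-b/s_i}\|u(t_i)\|-e^{-b/s_{i+1}}\|u(t_{i+1})\|\leq\int_{\J_i}|\partial_\nu u|.
\end{align*}
The sets $\J_i$ are disjoint and $\|u(t)\|$ is non-increasing. Summing over $i$, we find
\begin{align*}
\|u(T)\|\leq\|u(t_0)\|\leq e^{b/s_0}\int_\J|\partial_\nu u|,
\end{align*}
which is \eqref{obs}.

Finally let $\J=\Gamma\times(0,T)$ with $T\leq1$. There is a finite family of patches, depending only on $\Omega$ and $\sigma(\Gamma)$, that covers $\partial\Omega$ up to a set of measure $\sigma(\Gamma)/2$. One of them satisfies $\sigma(\Gamma\cap\Sigma)\geq2a$, with $a>0$ depending on the same data. The argument above then works with $t_*=0$ and $L=T$, so that $s_0=(1-q)T$.
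\end{proof}

\section{Proof of Theorem \ref{jensen}}
\label{sec:jensen}
In this section $D$, $B$ and $h$ are as in Theorem \ref{jensen}, with $\tau<(16\sqrt n)^{-1}$, and constants depend only on $n$. We denote by $\pi$ the projection $x\mapsto x'$ and put $g(x')=\partial_\nu h(x',\varphi(x'))$.

\subsection{Doubling index and hyperplane lemmas}
For $x\in\overline D$ let
\begin{align*}
H(x,r)=\int_{D\cap B(x,r)}h^2,\qquad N(x,r)=\log\frac{H(x,2r)}{H(x,r)}.
\end{align*}
A \emph{boundary cube} is a closed cube $Q$ with sides parallel to the axes and center $x_Q\in\partial D$. It is determined by its projection. If $\ell_Q$ is its diameter, we set
\begin{align*}
N^*(Q)=\sup_{x\in Q\cap\overline D,\ \ell_Q/2\leq r\leq\ell_Q}N(x,r),\qquad m(Q)=\ell_Q^{-1-n/2}H(x_Q,\ell_Q)^{1/2}.
\end{align*}
The quantity $m(Q)$ scales like the gradient of $h$. For $k\geq3$, divide $\pi(Q)$ into $2^{k(n-1)}$ equal cubes, and let $\mathcal B_k(Q)$ be the family of the corresponding boundary cubes. They are contained in $Q$ because $\tau$ is small. We need three results from \cite{LMNN}.

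\begin{thmx}[\cite{LMNN}, Lemmas 4, 7 and 8]
\label{lmnn}
Let $Q\subset\frac1{64}B$ be a boundary cube.
\begin{enumerate}[(i)]
\item For every $\varepsilon>0$, if $\tau$ is small enough in terms of $\varepsilon$, then $N(x,r)\leq(1+\varepsilon)N(x,2r)$ for $x\in\overline D\cap\frac14B$ and $r<1/16$.
\item There are $k_0\geq3$ and $N_0\geq1$ with the following property. If $k\geq k_0$, $\tau$ is small enough in terms of $k$, and $N^*(Q)>N_0$, then $N^*(q)\leq N^*(Q)/2$ for some $q\in\mathcal B_k(Q)$.
\item For every $N>0$ there is $k(N)\geq3$ with the following property. If $k\geq k(N)$, $\tau$ is small enough in terms of $N$, and $N^*(Q)\leq N$, then $h$ has no zeros in $q\cap D$ for some $q\in\mathcal B_k(Q)$.
\end{enumerate}
\end{thmx}

\subsection{An outline of the argument}
We want to bound the mean of $\log^+(m(Q)/|g|)$ over $\pi(Q)$. Replacing $Q$ by its subcubes costs a multiple of $N^*(Q)$, because this bounds the possible decrease of $\log m$. In one subcube the index is halved, and in the others it can grow only slightly, so on average it decays geometrically and the total cost is linear in $N^*(Q)$. When the index is bounded, we find instead a subcube in which $h$ has one sign. There $|g|$ dominates a multiple of a Poisson kernel, and the subdivision can stop.

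In \cite{De} the corresponding recursion is written for a supremum over all solutions, whose finiteness has to be known in advance. We avoid this by summing directly over the tree of cubes.

\subsection{Iteration at the boundary}
We isolate the combinatorial step, since it will be used again in Section \ref{sec:robin}. Let $W_0\subset\R^{n-1}$ be a cube, $K\geq2$ an integer and $p=K^{1-n}$. The children of a cube are the $K^{n-1}$ equal cubes into which it can be divided.

\begin{lemma}
\label{tree}
Let $g$ be measurable on $W_0$. Suppose that numbers $m(W)>0$ and $w(W)\geq1$ are assigned to $W_0$ and to all its descendants, and that for some $C_0$ each of these cubes $W$ has the following properties:
\begin{enumerate}[(a)]
\item every child $W'$ satisfies
\begin{align*}
w(W')\leq(1+p/4)w(W),\qquad m(W')\geq e^{-C_0w(W)}m(W);
\end{align*}
\item some child $W'$ satisfies either $w(W')\leq w(W)/2$ or
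\begin{align}
\label{stop}
\int_{W'}\log^+\frac{m(W')}{|g|}\leq C_0|W'|.
\end{align}
\end{enumerate}
Then
\begin{align*}
\int_{W_0}\log^+\frac{m(W_0)}{|g|}\leq\frac{5C_0}{p}\,w(W_0)|W_0|.
\end{align*}
\begin{proof}
Put $\mathcal A_0=\{W_0\}$. Among the children of the cubes of $\mathcal A_i$, call \emph{stopped} those that satisfy \eqref{stop}, and let $\mathcal A_{i+1}$ consist of the others. Let $S_i=\sum_{W\in\mathcal A_i}w(W)|W|$. Each child occupies the fraction $p$ of its parent, so (a) and (b) give
\begin{align*}
S_{i+1}\leq\left[(1-p)\left(1+\frac p4\right)+\frac p2\right]S_i\leq\left(1-\frac p4\right)S_i.
\end{align*}
Thus $\sum_iS_i\leq4S_0/p$. As $w\geq1$, the total measure of the cubes of $\mathcal A_i$ tends to zero, and the stopped cubes partition $W_0$ up to a null set. If $x$ lies in a stopped cube $W'$, we apply the second inequality in (a) to the ancestors of $W'$ and get
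\begin{align*}
\log^+\frac{m(W_0)}{|g(x)|}\leq\log^+\frac{m(W')}{|g(x)|}+C_0\sum_i\sum_{W\in\mathcal A_i}w(W)\mathbf 1_W(x).
\end{align*}
By \eqref{stop}, the integral of the right-hand side over $W_0$ is at most $C_0|W_0|+4C_0S_0/p$.
\end{proof}
\end{lemma}

\subsection{Cubes without zeros}
The stopping condition is supplied by the classical theory of positive harmonic functions in Lipschitz domains, for which we refer to \cite{K}, Chapter 1.

\begin{lemma}
\label{positive}
Let $q$ be a boundary cube such that $B(x_q,20\ell_q)\subset B$ and $h$ has no zeros in $D\cap B(x_q,20\ell_q)$. Then
\begin{align*}
\int_{\pi(q)}\log^+\frac{m(q)}{|g|}\leq C|\pi(q)|.
\end{align*}
\begin{proof}
After a translation, a dilation and a change of sign, we have $x_q=0$, $\ell_q=1$ and $h>0$. Let
\begin{align*}
D'=\{|x'|<5,\ \varphi(x')<x_n<5\},\qquad X=(0,\dots,0,3).
\end{align*}
Denote by $\mathcal G$ and $P$ the Green function and the Poisson kernel of $D'$ with pole at $X$. The Carleson estimate gives $h\leq Ch(X)$ in $D\cap B(0,1)$, hence $m(q)\leq Ch(X)$.

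By the Harnack inequality on $\partial B(X,1)$ and the maximum principle, $h-c\,h(X)\mathcal G\geq0$ in $D'\setminus B(X,1)$. This difference is harmonic and vanishes on the graph. Its extension by zero across the graph is therefore subharmonic, which means that $-\partial_\nu h\geq c\,h(X)P$ almost everywhere there. Consequently $|\partial_\nu h|\geq c\,m(q)P$ on $\Sigma=\partial D\cap B(0,1)$.

By Dahlberg's theorem \cite{Da}, $P$ is an $A_\infty$ weight with constants depending only on $n$. Such weights satisfy the reverse Jensen inequality. Since $c\leq\int_\Sigma P\,d\sigma\leq1$, we get $\int_\Sigma\log P\,d\sigma\geq-C$, and so
\begin{align*}
\int_\Sigma\log^+\frac1P\,d\sigma=\int_\Sigma\log^+P\,d\sigma-\int_\Sigma\log P\,d\sigma\leq C.
\end{align*}
The lemma follows because $\pi(q)\subset\pi(\Sigma)$.
\end{proof}
\end{lemma}

\subsection{Proof of the logarithmic estimate}
We first fix the parameters. Let $j$ be an integer with $2^j\geq42\sqrt n$, and set
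\begin{align*}
k=\max\big(k_0,\,k(2N_0)+j\big),\qquad K=2^k,\qquad p=K^{1-n}.
\end{align*}
Choose $\varepsilon>0$ with $(1+\varepsilon)^k\leq1+p/4$. Then choose $\tau$ so small that Theorem \ref{lmnn} holds with this $\varepsilon$ in (i), this $k$ in (ii) and $N=2N_0$ in (iii).

Let $Q_0$ be the boundary cube centered at the origin with diameter $\ell_0=1/64$, and let $W_0=\pi(Q_0)$. A descendant $W$ of $W_0$ is the projection of a boundary cube $Q\subset Q_0$, and its children are the projections of the cubes of $\mathcal B_k(Q)$. We apply Lemma \ref{tree} with
\begin{align*}
m(W)=m(Q),\qquad w(W)=\max(N^*(Q),N_0).
\end{align*}

To check (a), let $q\in\mathcal B_k(Q)$. Using Theorem \ref{lmnn}(i) $k$ times, we get $N^*(q)\leq(1+\varepsilon)^kN^*(Q)$, which is the first inequality. In the same way $N(x_q,2^i\ell_q)\leq2N^*(Q)$ for $0\leq i\leq k$. Adding these estimates gives
\begin{align*}
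H(x_q,\ell_q)\geq e^{-2(k+1)N^*(Q)}H(x_q,2\ell_Q)\geq e^{-2(k+1)N^*(Q)}H(x_Q,\ell_Q).
\end{align*}
Since $\ell_q<\ell_Q$, this implies $m(q)\geq e^{-(k+1)w(W)}m(Q)$.

To check (b), suppose first that $N^*(Q)>2N_0$. Then Theorem \ref{lmnn}(ii) provides a child with $w(W')\leq w(W)/2$. If $N^*(Q)\leq2N_0$, then by (iii) there is $\widetilde q\in\mathcal B_{k-j}(Q)$ such that $h$ has no zeros in $\widetilde q\cap D$. Take $q\in\mathcal B_j(\widetilde q)\subset\mathcal B_k(Q)$ whose projection contains the center of $\pi(\widetilde q)$. Then $|x_q-x_{\widetilde q}|\leq\ell_q$, and $B(x_q,20\ell_q)\subset\widetilde q$ by the choice of $j$. Lemma \ref{positive} shows that $\pi(q)$ satisfies \eqref{stop}.

Lemma \ref{tree} now yields
\begin{align}
\label{cubes}
\int_{W_0}\log^+\frac{m(Q_0)}{|g|}\leq C(N^*(Q_0)+1).
\end{align}
Let $\rho=1/(128\sqrt n)$, so that $\pi(\rho B)\subset W_0$, and put $M=\|h\|_{L^2(D\cap B)}$ and $\delta=\|h\|_{L^2(D\cap\rho B)}$. Clearly $m(Q_0)\geq\delta$. If $x\in Q_0\cap\overline D$ and $\ell_0/2\leq r\leq\ell_0$, then $\rho B\subset B(x,4r)$ and $B(x,8r)\subset B$. Hence
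\begin{align*}
N(x,r)\leq(1+\varepsilon)^2N(x,4r)\leq4\log(M/\delta).
\end{align*}
We insert this in \eqref{cubes} and use
\begin{align*}
\log^+(M/|g|)\leq\log(M/\delta)+\log^+(m(Q_0)/|g|).
\end{align*}
Since $d\sigma$ and $dx'$ are comparable, \eqref{logint} follows.\qed

\section{Neumann and Robin conditions}
\label{sec:robin}
We now prove Theorem \ref{robin}. As in \cite{BL} and \cite{De}, we begin by removing the Robin term with a positive factor. It is convenient to use the first eigenfunction $\phi$ of the Robin Laplacian, with eigenvalue $\mu$. It belongs to $W^{2,p}(\Omega)$ for every finite $p$ (\cite{Gr}, Section 2.4), and it is positive on $\overline\Omega$ by the Hopf lemma. Thus $\kappa=\phi^2$ is Lipschitz and bounded below. For $v\in H^1(\Omega)$,
\begin{align*}
\int_\Omega|\nabla(\phi v)|^2+\int_{\partial\Omega}\beta(\phi v)^2-\mu\int_\Omega(\phi v)^2=\int_\Omega\kappa|\nabla v|^2.
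\end{align*}
Therefore $v=e^{\mu t}u/\phi$ solves
\begin{align}
\label{weighted}
\kappa\,\partial_tv=\diver(\kappa\nabla v)\ \text{ in }\Omega,\qquad\partial_\nu v=0\ \text{ on }\partial\Omega,
\end{align}
and it is enough to prove the theorem for $v$. The following statement replaces Theorem \ref{jensen}.

\begin{proposition}
\label{neumann}
Let $D\subset\R^n$ have $\mathcal C^{1,1}$ boundary near $0\in\partial D$, and let $\kappa$ be Lipschitz and positive near $0$. There are a ball $B$ centered at $0$ and constants $\rho\in(0,1)$ and $C$ such that every weak solution $h\not\equiv0$ of $\diver(\kappa\nabla h)=0$ in $D\cap B$ with $\partial_\nu h=0$ on $\partial D\cap B$ satisfies \eqref{logint} with $|h|$ in place of $|\partial_\nu h|$.
\end{proposition}

For the proof we use Logunov's count of cubes with large index. Let $V\not\equiv0$ solve $\diver(A\nabla V)=0$ in the unit ball of $\R^n$, where $A$ is symmetric, uniformly elliptic and Lipschitz, and $A(0)=I$. For a small cube $Q$ of diameter $\ell_Q$, set
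\begin{align*}
N(Q)=\sup_{x\in Q,\ r<\ell_Q}\log\frac{\sup_{B(x,10nr)}|V|}{\sup_{B(x,r)}|V|}.
\end{align*}
This index does not increase when we pass to a subcube.

\begin{thmx}[\cite{Lo}, Theorem 5.1; \cite{GR}, Theorem 4.1; see also \cite{De}, Section 3.5]
\label{count}
There are $c>0$, $R_0>0$, $N_0\geq1$ and an integer $K_0>1$, independent of $V$, with the following property. If $Q\subset B(0,R_0)$ is divided into $K_0^n$ equal cubes, then fewer than $K_0^{n-1}/2$ of them have index greater than $\max(N(Q)/(1+c),N_0)$.
\end{thmx}

\begin{proof}[Proof of Proposition \ref{neumann}]
Write $D=\{x_n>\varphi(x')\}$ near the origin, with $\varphi(0)=0$ and $\nabla\varphi(0)=0$, and assume $\kappa(0)=1$. We flatten the boundary with a regularized normal; compare \cite{AE}, \cite{BM}. Let $\mathbf n=(-\nabla\varphi,1)$, let $\eta_r$ be a standard mollifier in $\R^{n-1}$ at scale $r$, and put
\begin{align*}
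\Phi(x',x_n)=(x',\varphi(x'))+x_n\,(\eta_{x_n}*\mathbf n)(x'),\qquad x_n\geq0.
\end{align*}
Since $\mathbf n$ is Lipschitz, the first derivatives of $\eta_{x_n}*\mathbf n$ are bounded and the second derivatives are $O(1/x_n)$. Hence $\Phi$ is of class $\mathcal C^{1,1}$. Also $\nabla\Phi(0)=I$, so $\Phi$ maps a small half-ball diffeomorphically onto a neighbourhood of $0$ in $\overline D$.

The function $V=h\circ\Phi$ solves $\diver(A\nabla V)=0$, with zero conormal derivative on $\{x_n=0\}$, where
\begin{align*}
A=(\kappa\circ\Phi)\,|\det\nabla\Phi|\,\big((\nabla\Phi)^T\nabla\Phi\big)^{-1}
\end{align*}
is Lipschitz. On $\{x_n=0\}$ the vector $\partial_n\Phi=\mathbf n$ is orthogonal to $\partial_i\Phi$ for $i<n$, so $a^{in}=0$ there. We extend these entries, and their transposes, as odd functions of $x_n$. We extend the other entries and $V$ as even functions. The extended matrix is Lipschitz and the equation holds in a full ball, which we dilate to the unit ball. In particular $V$ is of class $\mathcal C^{1,\alpha}$, and $\partial_nV=0$ on $\{x_n=0\}$.

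To a cube $W\subset\R^{n-1}$ with center $x_W$ and side $s$ we associate the cube $Q=W\times[0,s]$ and the numbers
\begin{align*}
m(W)=\sup_{B((x_W,0),\ell_Q/2)}|V|,\qquad w(W)=\max(N(Q),N_0).
\end{align*}
Let $g=V(\cdot,0)$, and let $W_0$ be a small fixed cube centered at the origin. We check the hypotheses of Lemma \ref{tree} with $K=K_0^i$, where $i$ is large.

The first inequality in (a) holds because the index is monotone. The second follows by using the definition of $N(Q)$ at the center of the child, at most $C\log K$ times.

For (b), suppose first that $N(Q)>2N_0$. Among the $K_0^n$ subcubes of $Q$, exactly $K_0^{n-1}$ have a face on $W$. By Theorem \ref{count}, one of them has index at most $\max(N(Q)/(1+c),N_0)$. Repeating this $i$ times, we find a child with $w(W')\leq w(W)/2$, provided $(1+c)^i\geq2$.

Suppose next that $N(Q)\leq2N_0$. Then $|V|\leq e^{2N_0}m(W)$ in the ball of radius $5n\ell_Q$ about $(x_W,0)$. We claim that
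\begin{align}
\label{face}
\max_W|g|\geq c_1m(W),
\end{align}
with $c_1>0$ independent of $V$ and $W$. If not, we rescale to $\ell_Q=m(W)=1$ and use interior $\mathcal C^{1,\alpha}$ estimates to pass to a limit. The limit is a non-zero solution of an elliptic equation with Lipschitz coefficients, and its Cauchy data vanish on $W$. This contradicts unique continuation \cite{GL}, and \eqref{face} is proved. We also have $|\nabla g|\leq Cm(W)/\ell_Q$ on $W$. So if $i$ is large, there is a child $W'$ on which $|g|\geq c_1m(W)/2$. As $m(W')\leq e^{2N_0}m(W)$, this child satisfies \eqref{stop}.

Lemma \ref{tree} gives
\begin{align*}
\int_{W_0}\log^+\frac{m(W_0)}{|g|}\leq Cw(W_0).
\end{align*}
Choose $\rho$ so small that $\overline D\cap\rho B$ corresponds, in the new coordinates, to a subset of the ball inscribed in $W_0\times\R$ and centered at the origin. With $M=\|h\|_{L^2(D\cap B)}$ and $\delta=\|h\|_{L^2(D\cap\rho B)}$ we have $m(W_0)\geq c\delta$. The standard three-ball and doubling inequalities for $V$, which follow from \cite{GL}, give $w(W_0)\leq C(1+\log(M/\delta))$. We conclude as at the end of Section \ref{sec:jensen}.
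\end{proof}

\begin{proof}[Proof of Theorem \ref{robin}]
Let $\phi_j$ and $\ld_j\geq0$ now be the Neumann eigenfunctions and eigenvalues of $-\kappa^{-1}\diver(\kappa\nabla)$, and let $\|\cdot\|$ be the norm of $L^2(\Omega,\kappa\,dx)$. We run the argument of Section \ref{sec:obs} for \eqref{weighted}, with traces in place of normal derivatives. It used three estimates, and each has a counterpart here.

First, \eqref{traces} holds for the traces of the $\phi_j$, by the trace theorem and the Weyl bound. Second, \eqref{spec} holds for the Neumann problem with a Lipschitz density in a $\mathcal C^{1,1}$ domain, by Theorem 1 of \cite{BM}. Third, the function $h(x,\xi)$ in the proof of Proposition \ref{interp} now solves $\diver(\kappa\nabla h)=0$ in $D=\Omega\times\R$, with $\partial_\nu h=0$ on $\partial D$. Proposition \ref{neumann} applies to it at every point $(x_0,0)$ with $x_0\in\partial\Omega$, and gives \eqref{twoconst} with $|h|$ in place of $|\partial_\nu h|$.

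We define the patches using the balls provided by Proposition \ref{neumann}; they cover $\partial\Omega$. The proofs of Proposition \ref{interp} and Theorem \ref{dirichlet} then need no other change.
\end{proof}

\section{Boundary controls}
\label{sec:control}
The deduction of Corollary \ref{control} is standard (compare \cite{AEWZ}), and we include it for completeness. Let $S(t)$ be the heat semigroup for the boundary condition under consideration. Put $\mathcal Ov=-\partial_\nu v$ in the Dirichlet case and $\mathcal Ov=v|_{\partial\Omega}$ in the Robin case. By \eqref{rellich} or the trace theorem,
\begin{align*}
\|\mathcal OS(t)\zeta\|_{L^2(\partial\Omega)}\leq Ct^{-3/4}\|\zeta\|_{L^2(\Omega)},\qquad0<t\leq T.
\end{align*}
For a bounded control $f$, the solution $y$ is defined by
\begin{align*}
\int_\Omega y(t)\zeta=\int_\Omega y_0\,S(t)\zeta+\int_0^t\int_{\partial\Omega}f(\cdot,t')\,\mathcal OS(t-t')\zeta\,d\sigma\,dt'
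\end{align*}
for all $\zeta\in L^2(\Omega)$. In particular $y(t)\to y_0$ in $L^2(\Omega)$ as $t\to0$.

\begin{proof}[Proof of Corollary \ref{control}]
Apply Theorem \ref{dirichlet} or Theorem \ref{robin} to the image of $\J$ under $t\mapsto T-t$. It follows that
\begin{align*}
\mathcal OS(T-\cdot)\zeta\big|_\J\longmapsto-\int_\Omega y_0\,S(T)\zeta
\end{align*}
is a well-defined functional of norm at most $C\|y_0\|_{L^2(\Omega)}$ on a subspace of $L^1(\J)$. By the Hahn--Banach theorem it is represented by some $f\in L^\infty(\J)$ with the same bound. For this control $y(T)=0$, which proves (i).

For (ii), suppose that $|f|\leq1-\eta$ on a set $\J\subset\Gamma\times(t_0,T)$ of positive measure, where $\eta,t_0>0$. For $0<s<t_0$, the control $f(\cdot,\cdot+s)$ brings $y(s)$ to zero at time $T-s$. Let the datum $y_0-y(s)$ evolve freely up to time $t_0-s$, and then apply (i) on $(t_0-s,T-s)$ with the set $\J$ shifted back by $s$. This gives a control $f_s$, vanishing outside the shifted set, that brings $y_0-y(s)$ to zero at time $T-s$. By translation invariance,
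\begin{align*}
\|f_s\|_{L^\infty}\leq C\|y_0-y(s)\|_{L^2(\Omega)}
\end{align*}
with $C$ independent of $s$. For small $s$ the right-hand side is less than $\eta$. The control $f(\cdot,\cdot+s)+f_s$ is then admissible and brings $y_0$ to zero before time $T$, a contradiction.

Finally, the mean of two optimal controls is optimal. It therefore has modulus one almost everywhere on $\Gamma\times(0,T)$, which forces the two controls to agree.
\end{proof}

\end{document}
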